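\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\DR}{\mathrm{DR}}
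\newcommand{\per}{\mathrm{per}}
\newcommand{\alg}{\mathrm{alg}}

\title[Crystalline Hodge parameters for $\GL_2$]{A geometric interpretation of crystalline Hodge parameters for $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11S37, Secondary 11F80, 11G18, 14F30}

\begin{document}

\begin{abstract}
Let $K\neq\Q_p$ be an unramified extension of $\Q_p$ with $p\geq5$. We express the Hodge parameters of a generic non-critical automorphic crystalline representation of rank two over $K$ by crystalline periods on unitary Shimura surfaces, and deduce that a purely local Banach representation of $\GL_2(K)$ detects them in completed cohomology. When $K$ is quadratic and the weight is parallel, we obtain this only up to Galois conjugation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A crystalline Galois representation carries two kinds of information: the eigenvalues of Frobenius and the position of the Hodge filtration. The classical local Langlands correspondence accounts only for the former. One of the basic tasks of the $p$-adic Langlands program is to locate the latter inside the representations of general linear groups furnished by completed cohomology. Over $\Q_p$ there has been decisive progress on this task in every rank. Over a larger field, however, there is one filtration for each embedding, and their relative position has remained unexplained even in rank two. In this article we identify this relative position, for unramified fields, with a ratio of crystalline periods on a unitary Shimura surface. We then use a Rapoport--Zink space to transfer it to representation theory.

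To be more precise, let $K$ be the unramified extension of $\Q_p$ of degree $f$, and put $J=\GL_2(K)$. Let $\pi$ be an automorphic representation, unramified at $p$, of a definite unitary similitude group $G$ in two variables such that $J$ is a factor of $G(\Q_p)$. It gives rise to a two-dimensional crystalline representation $r$ of $\mathrm{Gal}(\overline K/K)$. It also gives rise to a unitary Banach representation $\widehat\Pi$ of $J$, the $\pi$-part of completed cohomology. The locally algebraic subrepresentation $\pi_\alg\subset\widehat\Pi$ records the Frobenius eigenvalues $\alpha,\beta$ of $r$ and its Hodge--Tate weights, whose differences we denote by $k_j+1$ for $j\in\Z/f\Z$. If $r$ is generic and non-critical (Definition~\ref{dfn:generic}), what remains of $r$ is a point $x(r)$ of the $(f-1)$-dimensional space
\[
\mathcal X=\Bigl\{x\in(E^\times)^{\Z/f\Z}\ \Big|\ \prod\nolimits_i x_i=\gamma\Bigr\},\qquad \gamma=\beta/\alpha,
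\]
where $E$ is the coefficient field. We call $x(r)$ the {\em Hodge parameter} of $r$.

When $f=1$ there is no parameter, and Berger and Breuil \cite{bb} show that the Banach representation attached to an irreducible $r$ is just the universal unitary completion of $\pi_\alg$. When $f\geq2$, Breuil attaches to $r$ in \cite{br12} a representation built from locally analytic principal series, and points out that it does not see $x(r)$. More recently Ding \cite{dingb}, and then Breuil and Ding \cite{bd}, have recovered the Hodge filtration for $\GL_n(\Q_p)$ from an explicit local representation occurring in completed cohomology. Ding's construction applies to $\GL_n(K)$ as well, but it treats one embedding at a time. For $n=2$ the result is independent of $x(r)$, as noted in the introduction of \cite{dingb}. For $f=2$, Ding predicts in \cite[Conjecture~1.7]{dinga} that $x(r)$ is carried by certain extensions involving supersingular constituents, and he computes the dimensions of the relevant extension groups under a hypothesis.

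Our aim is to construct a local representation which does detect $x(r)$. For each $i\in\Z/f\Z$ we consider a two-dimensional Rapoport--Zink space $\cM_i$ with an action of $J$. Its reduced scheme consists of two families of projective lines. Let $\cB_i$ be the Banach space whose dual is the space of bounded $2$-forms on $\cM_i$ of the appropriate weight. Periods along the two families define two maps $z_i,z_i'\colon V\to\cB_i$, where $V$ is the algebraic factor of $\pi_\alg$. The spherical vector defines a map $\iota\colon V\to\widehat\pi_\alg$ to the universal unitary completion. For $x\in\mathcal X$, we let $\Pi(x)$ be the quotient of $\widehat\pi_\alg\oplus\bigoplus_i\cB_i$ by the relations
\[
z_i=p(1+\gamma)(1-x_i)\,\iota,\qquad z_i'=t\,(x_i-\gamma)\,\iota .
\]
Here $t$ is a Hecke eigenvalue of $\pi_\alg$; see Definition~\ref{dfn:Pi} for details. No global object enters this construction. With $G$ as in Section~\ref{sec:surfaces}, we prove the following.

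\begin{thm}\label{thm:intro} $(=$ Theorem~$\ref{thm:main})$
Suppose that $p\geq5$, $f\geq2$, and that $r$ is generic and non-critical. If $f\geq3$, or if $f=2$ and $k_0\neq k_1$, then for every $x\in\mathcal X$ we have
\[
\dim\Hom_J\bigl(\Pi(x),\widehat\Pi\bigr)=\begin{cases}1&\text{if }x=x(r),\\0&\text{otherwise},\end{cases}
\]
and a nonzero homomorphism is injective on $\pi_\alg$. If $f=2$ and $k_0=k_1$, the same statement holds either for $r$ or for its conjugate under $\mathrm{Gal}(K/\Q_p)$.
\end{thm}

The proof has three steps. The space $\cM_i$ uniformizes the basic locus of a Shimura surface $X_i$, and this locus supports an ample divisor. Hence homomorphisms $\cB_i\to\widehat\Pi$ are the same as {\em classical} holomorphic eigenforms on $X_i$, and it suffices to compute the two periods of such a form. Next, the $\pi$-part of the cohomology of $X_i$ is a tensor product of two conjugates of $r$. This description is only an abstract isomorphism of Galois modules, so it does not tell us which tensors are the classes of the basic curves. We find them by means of an orthogonality relation between Frobenius and the partial Hodge filtrations (Proposition~\ref{prop:orth}), which is the main new ingredient. Finally, the intersection numbers of the basic curves fix the remaining constant and yield a period formula (Theorem~\ref{thm:period}).

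\begin{rem}
Scholze \cite{sch} shows, in a quaternionic setting and under a residual irreducibility assumption, that the representation of $J$ in completed cohomology determines the local Galois representation. His argument applies a functor defined by the Lubin--Tate tower; it does not produce a local representation from $r$ or a formula for $x(r)$. The idea of reading a Hodge filtration from differential forms on a uniformizing space goes back to Breuil \cite{br04} and to Dospinescu and Le Bras \cite{dlb}, who use the Drinfeld half plane and its coverings in the special and supercuspidal cases. The basic curves and their intersection numbers are studied by Helm \cite{helm} and by Tian and Xiao \cite{tx}. At totally split primes, partial Frobenii and partial Hodge filtrations are compared by Loeffler and Zerbes \cite{lz} by a different method.
\end{rem}

\begin{rem}
We do not claim that $\Pi(x(r))$ is admissible or that it embeds in $\widehat\Pi$, and we do not prove \cite[Conjecture~1.7]{dinga} itself. Ramified fields and critical representations are not treated. The origin of the ambiguity for $f=2$ and $k_0=k_1$ is explained in Remark~\ref{rem:amb}.
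\end{rem}

After fixing notation in Section~\ref{sec:notation}, we describe the Shimura surfaces and their basic loci in Section~\ref{sec:geom}. The orthogonality relation is proved in Section~\ref{sec:frob}, and the necessary automorphic facts are collected in Section~\ref{sec:aut}. We compute the periods in Section~\ref{sec:per} and deduce Theorem~\ref{thm:intro} in Section~\ref{sec:main}.

\section{Notation}\label{sec:notation}

\subsection{Generality}
Let $p\geq5$ be a prime, $W$ the ring of Witt vectors of $\overline{\mathbf F}_p$ and $\sigma$ its Frobenius. Let $K\subset W[1/p]$ be of degree $f\geq2$ over $\Q_p$. Put $q=p^f$, $\tau_i=\sigma^i|_K$, $J=\GL_2(K)$ and $J_0=\GL_2(\cO_K)$. We fix an isomorphism $\overline\Q_p\cong\mathbf C$. Galois representations have coefficients in a sufficiently large finite extension $E$ of $K$. All other representations, all rigid spaces and all de Rham cohomology groups are taken over $L=E\cdot W[1/p]$. Homomorphisms of Banach representations are continuous.

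For a scheme or a formal scheme $X$ over $W$, we write $\overline X$ for its special fibre and $X^{\rm an}$ for its rigid generic fibre. Given a rank two bundle on $X$ and two lines in its fibre at a point of $X^{\rm an}$, their {\em distance} is $|b\wedge b'|$, where $b,b'$ are primitive generators. We put $\epsilon=|p|^{1/3}$, so that $|p|<\epsilon^2<\epsilon<|p|^{1/(p-1)}$.

\subsection{Hodge parameters}\label{sec:hodge}
Let $r$ be a two-dimensional crystalline representation of $\mathrm{Gal}(\overline K/K)$ whose Hodge--Tate weights at $\tau_j$ differ by $k_j+1\geq1$. Put $D_i=D_{\rm cris}(r)\otimes_{K\otimes E,\tau_i\otimes1}L$. Frobenius induces linear isomorphisms $\varphi\colon D_{i+1}\to D_i$. Set $D=D_0$, and let $\alpha,\beta$ be the eigenvalues of $\Phi=\varphi^f$ on $D$. For $i\in\Z$, let $\ell_i\subset D$ be the image under $\varphi^i$ of the Hodge line of $D_i$. Then $\ell_{i+f}=\Phi\ell_i$.

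\begin{dfn}\label{dfn:generic}
We call $r$ {\em generic and non-critical} if $\alpha\neq\pm\beta$ and no $\ell_i$ is stable under $\Phi$. In this case, choose eigenvectors $e_1,e_2$ for $\alpha,\beta$ and write $\ell_i=L(e_1+a_ie_2)$. The {\em Hodge parameter} of $r$ is $x(r)=(a_{i+1}/a_i)_{i\in\Z/f\Z}$.
\end{dfn}

We have $a_{i+f}=\gamma a_i$ with $\gamma=\beta/\alpha$, so $x(r)$ lies in $\mathcal X$. The filtered $\varphi$-module of $r$, and hence $r$ itself, is determined by $\alpha$, $\beta$, the Hodge--Tate weights and $x(r)$.

\section{Fundamentals of unitary Shimura surfaces}\label{sec:geom}

\subsection{The surfaces and their coefficients}\label{sec:surfaces}
Let $F$ be a totally real field of even degree at least $4$ in which $p$ is unramified, and let $v$ be a place with $F_v=K$. Let $M/F$ be a CM extension in which all places above $p$ split. Choose a place of $M$ above each of them, and call $w$ the one above $v$. Let $B$ be the quaternion algebra over $F$ ramified exactly at the infinite places. We consider the $\Q$-group
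\[
G=\{(b,z)\in(B^\times\times M^\times)/F^\times\mid \mathrm{Nrd}(b)z\bar z\in\mathbf G_m\}.
\]
It is a definite unitary similitude group, quasi-split at all finite places. The chosen places give a decomposition $G(\Q_p)=J\times G_p^v$. Fix a hyperspecial subgroup $U_p^v\subset G_p^v$ and a sufficiently small compact open subgroup $U^p\subset G(\mathbf A_{\rm fin}^p)$. Fix also an irreducible algebraic representation $V\otimes V^v$ of $J\times G^v_p$, where
\[
V=\bigotimes\nolimits_{j\in\Z/f\Z}\bigl(\Sym^{k_j}K^2\otimes{\det}^{l_j}\bigr)\otimes_{K,\tau_j}L .
\]

A {\em type} is a subset of $\Z/f\Z$ with two elements. We write it as $\{n,m\}$ with $0<a:=m-n<f$; either element may play the role of $m$. The embeddings $\tau_n,\tau_m$ determine two real places of $F$. Replacing $B$ by the algebra which is split at these two places and has the same invariants elsewhere, we obtain an inner form $G'$ of $G$ with the same finite ad\`elic points.

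Let $X=X_{n,m}$ be the base change to $W$ of Kottwitz's model \cite{kot} of the Shimura variety of $G'$ of level $J_0U_p^vU^p$, for the following signature. It classifies polarized abelian schemes $A$ with $\cO_M$-action such that:
\begin{itemize}
\item[--] the cotangent space of $A[w^\infty]$ is $\omega_n\oplus\omega_m$, where $\omega_j$ is a line bundle on which $\cO_K$ acts by $\tau_j$;
\item[--] the $p$-divisible groups at the other chosen places are \'etale.
\end{itemize}
The scheme $X$ is a smooth surface over $W$, and it is projective since $G'$ is anisotropic modulo its centre \cite{lan}. It is defined over $\cO_K$, and $\sigma^*X_{n,m}=X_{n+1,m+1}$.

Let $\bigoplus_j\cH_j$ be the contravariant Dieudonn\'e crystal of $A[w^\infty]$, decomposed under $\cO_K$ into pieces of rank two. For $j=n,m$, let $\Omega_j$ be the image of the Kodaira--Spencer map $\omega_j\otimes(\cH_j/\omega_j)^{-1}\to\Omega^1_X$. Grothendieck--Messing theory gives
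\begin{equation}\label{eq:KS}
\Omega^1_X=\Omega_n\oplus\Omega_m .
\end{equation}
The dual of $V\otimes V^v$ defines an \'etale local system on the generic fibre and an isocrystal
\[
\cV=\bigotimes\nolimits_j\bigl(\Sym^{k_j}\cH_j\otimes(\det\cH_j)^{l_j}\bigr)\otimes\cV^v .
\]
Let $\cW\subset\cV\otimes\Omega^2_X$ be the subbundle obtained on replacing $\Sym^{k_j}\cH_j$ by $\omega_j^{k_j}$ for $j=n,m$. We write $H(X)=H^2_{\rm dR}(X,\cV)$. This is also the rigid cohomology of $\overline X$, so the relative Frobenius induces an isomorphism $\varphi\colon H(X_{n+1,m+1})\to H(X_{n,m})$.

\subsection{The basic locus}
The Frobenius $\Fr\colon\cH_j^{(p)}\to\cH_{j+1}$ is an isomorphism unless $j\in\{n,m\}$. In the latter case its determinant is $p$ times a unit, and its kernel on $\overline X$ is $\omega_j^{(p)}$. On $\overline X$, the map $\Fr^a\colon\cH_n^{(p^a)}\to\cH_m$ therefore has kernel $\omega_n^{(p^a)}$, and its image is a horizontal line subbundle $\cC_m$. Let $Z_m\subset\overline X$ be the locus where $\omega_m=\cC_m$. We define $Z_n$ in the same way, writing the type as $\{m,n+f\}$. These are the Goren--Oort divisors of \cite{helm,tx}. We include proofs of the properties that we need.

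\begin{lem}\label{lem:GO}
\begin{enumerate}
\item The curve $Z_m$ is smooth with conormal bundle $\Omega_m$. In particular $Z_n$ and $Z_m$ meet transversally.
\item The union $Z_n\cup Z_m$ is the locus where $A[w^\infty]$ is isoclinic.
\item Let $\widehat X$ be the completion of $X$ along $Z_n\cup Z_m$. For every vector bundle $\mathcal E$ on $X$, the map $H^0(X,\mathcal E)\to H^0(\widehat X,\mathcal E)$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\cC_m$ is horizontal, the differential of a local equation of $Z_m$ generates $\Omega_m$ along $Z_m$.

(2) At a point of $Z_m$, the map $\Fr^f$ on $\cH_n$ is divisible by $p$. Its determinant has valuation $2$, so $p^{-1}\Fr^f$ is bijective. Outside $Z_n\cup Z_m$, the reduction of $\Fr^f$ maps $\cC_n$ onto itself, so the slope $0$ occurs.

(3) A line bundle with connection on $X$ is numerically trivial on $\overline X$. Thus we have numerical equivalences
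\begin{equation}\label{eq:num}
Z_m\equiv p^a\omega_n-\omega_m,\qquad Z_n\equiv p^{f-a}\omega_m-\omega_n,\qquad \det\omega_A\equiv2(\omega_n+\omega_m).
\end{equation}
Since $\det\omega_A$ is ample, so is $(p^{f-a}+1)Z_m+(p^a+1)Z_n\equiv(q-1)(\omega_n+\omega_m)$. Its line bundle is a monomial in the $\omega_j$ and the $\det\cH_j$, and so it lifts to $X$. Hence there is a section $s$ of an ample line bundle $\mathcal L$ on $X$ whose zero set in $\overline X$ is $Z_n\cup Z_m$. For fixed $c$ and large $N$, Serre duality and Serre vanishing show that $H^0$ and $H^1$ of $(\mathcal E/p^c)\otimes\mathcal L^{-N}$ are zero. Therefore $H^0(\mathcal E/p^c)=H^0(\mathcal E/(p^c,s^N))$, and we pass to the limit.
\end{proof}

Let $\cM=\cM_{n,m}$ be the Rapoport--Zink space over $W$ of deformations, by quasi-isogenies of any height, of an isoclinic $p$-divisible group of height $2f$ with $\cO_K$-action of type $\{n,m\}$. Let $\bigoplus_j\mathbf N_j$ be the isocrystal of this group. The spaces $\mathbf V_j=\mathbf N_j^{\Fr^f=p}$ have dimension two over $K$, and $\Fr$ maps $\mathbf V_j$ isomorphically to $\mathbf V_{j+1}$. We identify the group of self-quasi-isogenies with $J$ in such a way that each $\mathbf V_j$ is the dual of the standard representation.

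Let $g_s$ run through representatives of the finite set $G(\Q)\backslash(G_p^v\times G(\mathbf A^p_{\rm fin}))/U_p^vU^p$. The groups $\Gamma_s=G(\Q)\cap g_sU_p^vU^pg_s^{-1}$ are torsion free cocompact lattices in $J$. They act on $V^v$ through $U_p^v$.

\begin{prop}\label{prop:RZ}
There is an isomorphism $\widehat X\cong\coprod_s\Gamma_s\backslash\cM$ compatible with the $p$-divisible groups and with the prime-to-$p$ Hecke correspondences. The isocrystal $\cV$ pulls back to the constant isocrystal $(V\otimes V^v)^\vee$ on $\cM$.
\end{prop}

\begin{proof}
See \cite[Theorem~6.30]{rz}. The Hasse principle holds for $G'$ since the number of variables is even \cite[Section~7]{kot}. The inner form occurring in the uniformization is definite and agrees with $G'$ at all finite places, so it is $G$.
\end{proof}

We keep the notation $Z_n$, $Z_m$ for the corresponding curves on $\cM$.

\begin{lem}\label{lem:curves}
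\begin{enumerate}
\item The components $C_\Lambda$ of $Z_m\subset\cM$ are indexed by the lattices $\Lambda\subset\mathbf V_n$. On $C_\Lambda$ the crystal $\cH_n$ is the constant crystal $\Lambda\otimes\cO$, and $\omega_n$ identifies $C_\Lambda$ with the projective line of $\Lambda/p\Lambda$. The normal bundle of $C_\Lambda$ in the special fibre has degree $-2p^a$.
\item The curve $C_\Lambda$ meets the component of $Z_n$ indexed by $\Lambda'\subset\mathbf V_m$ if and only if $\Fr^a\Lambda$ is a sublattice of $\Lambda'$ of index $q$. They then meet in one point.
\end{enumerate}
\end{lem}

\begin{proof}
A point of $\cM(\overline{\mathbf F}_p)$ is a pair of $W$-lattices $\mathsf M_n\subset\mathbf N_n$, $\mathsf M_m\subset\mathbf N_m$ such that $\Fr^a\mathsf M_n\subset\mathsf M_m$ and $\Fr^{f-a}\mathsf M_m\subset\mathsf M_n$, both with colength one. It lies on $Z_m$ exactly when $\mathsf M_n$ is generated by a lattice $\Lambda\subset\mathbf V_n$. Such a point is determined by $\Lambda$ and by the line $\omega_n$, both of which are arbitrary.

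A component $C$ of $Z_m$ is a smooth curve, and it is projective by \cite[Proposition~2.32]{rz}. On $C$, the operator $p^{-1}\Fr^f$ makes $\cH_n$ a unit-root crystal. The associated local system is a lattice in the constant system $\mathbf V_n$, hence a constant lattice $\Lambda$. The map from $C$ to the projective line given by $\omega_n$ is \'etale by Lemma~\ref{lem:GO}~(1), so it is an isomorphism. On $C$ we have $\deg\omega_n=-1$ and $\deg\omega_m=\deg\cC_m=p^a$, and (\ref{eq:num}) gives the degree of the normal bundle. Statement (2) follows from the description of the points.
\end{proof}

\subsection{Crystalline periods}\label{sec:periods}
We abbreviate $X_{i,i+1}$ and $\cM_{i,i+1}$ to $X_i$ and $\cM_i$. For this type we identify $\mathbf V_i$ with $\mathbf V_{i+1}$ by $\Fr$, and we choose a $J_0$-stable lattice $\Lambda_0$ in it. Both families of curves on $\cM_i$ are then indexed by the set $J/J_0$ of lattices. Put
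\[
S=\bigoplus\nolimits_s\bigl\{\Gamma_s\text{-equivariant functions }J/J_0\to(V\otimes V^v)^\vee\bigr\}.
\]
By Proposition~\ref{prop:RZ} and Lemma~\ref{lem:curves}, the trace maps identify both $H^2_{\rm rig}(Z_{i+1},\cV)$ and $H^2_{\rm rig}(Z_i,\cV)$ with $S$.

\begin{dfn}
The {\em period maps} $\per,\per'\colon H(X_i)\to S$ are the restrictions to $Z_{i+1}$ and to $Z_i$, respectively.
\end{dfn}

Let $\mathrm{Gys}\colon S\to H(X_i)$ be the Gysin map of $Z_{i+1}$. Define $(T\phi)(\Lambda')=\sum\phi(\Lambda)$, where $\Lambda$ runs through the sublattices of $\Lambda'$ of index $q$; this is the Hecke operator $J_0\,\mathrm{diag}(p^{-1},1)J_0$. Lemmas~\ref{lem:GO}~(1) and \ref{lem:curves} give
\begin{equation}\label{eq:int}
\per\circ\mathrm{Gys}=-2p,\qquad \per'\circ\mathrm{Gys}=T .
\end{equation}

\section{Frobenius and partial Hodge filtrations}\label{sec:frob}

Let $X$ be of type $\{n,m\}$ and write $\cV=\Sym^{k_m}\cH_m\otimes\cV^{(m)}$. The de Rham complex $\DR(\cV)$ has the subcomplex
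\begin{equation}\label{eq:Fm}
\cF_m(\cV)=\omega_m^{k_m}\otimes\cV^{(m)}\otimes\bigl(\Omega_m\wedge\Omega^{\bullet-1}\bigr).
\end{equation}
Indeed $\nabla\omega_m\subset\omega_m\otimes\Omega^1+\cH_m\otimes\Omega_m$, and $\Omega_m$ is generated formally locally by the differential of the position of $\omega_m$ in a horizontal basis. We define the {\em partial Hodge filtration} $\Fil_m\subset H(X)$ as the image of $\HH^2(X,\cF_m(\cV))$. The same definitions apply to $\cV^\vee$. Since $\Omega_m\wedge\Omega_m=0$, the cup product induces a pairing of complexes
\begin{equation}\label{eq:pair}
\cF_m(\cV)\otimes\bigl(\DR(\cV^\vee)/\cF_m(\cV^\vee)\bigr)\longrightarrow\Omega^\bullet .
\end{equation}
By GAGA, all these cohomology groups may be computed on $X^{\rm an}$.

\subsection{Thin tubes}

\begin{lem}\label{lem:tube}
Let $\mathfrak S$ be a smooth $p$-adic formal scheme over $W$ and $s\colon\mathfrak S\to X$ a morphism. Let $\mathcal T_s\subset\mathfrak S^{\rm an}\times X^{\rm an}$ be the open tube of radius $\epsilon$ around the graph of $s$. Parallel transport of $\omega_n$ and $\omega_m$ identifies $\mathcal T_s$ with the space of pairs of lines in $s^*\cH_n$ and $s^*\cH_m$ at distance less than $\epsilon$ from $s^*\omega_n$ and $s^*\omega_m$.
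\end{lem}

\begin{proof}
The question is local. Choose \'etale coordinates on $X$, and let $y=(y_1,y_2)$ be their differences with their pullbacks by $s$. Then $\mathcal T_s$ is the relative polydisc $|y|<\epsilon$. Parallel transport is given by a Taylor series. Hence, in a basis adapted to $s^*\omega_j$, the slope of the transported line $\omega_j$ has the form $\sum_{\nu\neq0}c_\nu y^\nu/\nu!$ with $c_\nu\in\cO(\mathfrak S)$. By (\ref{eq:KS}), the linear terms of the two slopes form an invertible matrix over $\cO(\mathfrak S)$. Since $|\nu!|\geq|p|^{(|\nu|-1)/(p-1)}$, the higher terms have norm strictly less than $\epsilon'$ on the closed polydisc of any radius $\epsilon'<\epsilon$. The two slopes therefore define an automorphism of the relative polydisc.
\end{proof}

Let $X$ and $X'$ be two of our surfaces whose types both contain $m$. Let $g\colon\overline X\to\overline{X}{}'$ be a morphism, given together with an $\cO_M$-linear quasi-isogeny $A\to g^*A'$ which respects the polarizations up to a scalar. These data induce a map $g^*$ on de Rham cohomology. For each local lift $\tilde g$ of $g$, they also identify $\tilde g^*\cH'_m$ with $\cH_m$ on the generic fibre.

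\begin{lem}\label{lem:transport}
Let $\cU\subset X^{\rm an}$ be an admissible open subset on which $\omega_m$ is at distance less than $\epsilon$ from $\tilde g^*\omega'_m$, the distance being measured in $\tilde g^*\cH'_m$. If $\theta\in H(X')$ lies in $\Fil_m$, then $g^*\theta$ maps to zero in $\HH^2(\cU,\DR(\cV)/\cF_m(\cV))$. The same holds for $\cV^\vee$.
\end{lem}

\begin{proof}
The tubes $\mathcal T_{\tilde g}$ glue to a tube $\mathcal T\subset X^{\rm an}\times X'^{\,\rm an}$. Let $p_1,p_2$ be its projections. On $\mathcal T$ the pullbacks of the isocrystals are identified, and $p_1^*g^*\theta=p_2^*\theta$ by the definition of functoriality in rigid cohomology. Let $Y\subset p_1^{-1}(\cU)$ be the locus where $p_1^*\omega_m=p_2^*\omega'_m$. By Lemma~\ref{lem:tube} and our assumption, $p_1\colon Y\to\cU$ is a locally trivial bundle of open discs.

The triple $(\cH_m,\nabla,\omega_m)$ on $Y$ is the pullback of the corresponding triple from either factor. Thus (\ref{eq:Fm}) defines a subcomplex $\cF_m$ on $Y$, and both $p_1^*$ and $p_2^*$ respect $\cF_m$. It follows that $p_1^*g^*\theta$ vanishes in $\HH^2(Y,\DR/\cF_m)$. Integration in the disc coordinate is a homotopy which preserves $\cF_m$. Hence $p_1^*$ is an isomorphism on the cohomology of $\DR/\cF_m$, and the claim follows.
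\end{proof}

Let $h$ be a local lift of an equation of $Z_m$. The open subsets
\[
\cN=\{|h|<\epsilon\},\qquad\cU=\{|h|>\epsilon^2\}
\]
do not depend on $h$, and they form an admissible covering of $X^{\rm an}$.

\begin{lem}\label{lem:N}
The map $\HH^2(\cN,\cF_m(\cV))\to H^2_{\rm dR}(\cN,\cV)$ is bijective.
\end{lem}

\begin{proof}
We may replace $\cN$ by the part around one component $C=C_\Lambda$ of $Z_m$. The isocrystals are constant there, so $\omega_n$ and $\omega_m$ define period maps $u_n\colon\cN\to\PP(\mathbf N_n)$ and $u_m\colon\cN\to\PP(\mathbf N_m)$. Choose a basis $\delta_1,\delta_2$ of $\Lambda$. Let $y$ and $z$ be the coordinates of the lines spanned by $\delta_1+y\delta_2$ and by $\Fr^a\delta_1+z\Fr^a\delta_2$, and let $d$ denote the distance on $\PP^1$. We claim that $(u_n,u_m)$ gives an isomorphism
\begin{equation}\label{eq:N}
\cN\cong\{(y,z)\in\PP^1\times\PP^1\mid d(z,y^{p^a})>\epsilon^2\}.
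\end{equation}

Let $\mathfrak S$ be a small affine open subset of the formal projective line of $\Lambda$, say with $|y|\leq1$. Lift the inclusion $\overline{\mathfrak S}\subset C$ to a morphism $s\colon\mathfrak S\to X$. Then $s^*\cH_n=\Lambda\otimes\cO$. After composing $s$ with an automorphism of $\mathfrak S$ congruent to the identity, we may assume that $u_n(s(y))=y$. A point $Q\in\cN$ specializing to $\overline{\mathfrak S}$ is at distance less than $\epsilon$ from some $s(y)$. By Lemma~\ref{lem:tube} we have $|u_n(Q)-y|<\epsilon$, so $Q$ is also at distance less than $\epsilon$ from $s(u_n(Q))$. Therefore $Q\mapsto(u_n(Q),Q)$ identifies this part of $\cN$ with the locus in $\mathcal T_s$ where the first line equals $s^*\omega_n$. This locus is the space of lines in $s^*\cH_m$ at distance less than $\epsilon$ from $s^*\omega_m$.

The bundle $s^*\cH_m$ has the basis $d_1=p^{-1}(\Fr^a\delta_1+y^{p^a}\Fr^a\delta_2)$, $d_2=\Fr^a\delta_2$. Modulo $p$, the line $s^*\omega_m$ is $\cC_m$, which is spanned by $d_2$. The lines in question are thus spanned by $d_2+\mu d_1$ with $|\mu|<\epsilon$, and their coordinate is $z=y^{p^a}+p/\mu$. This proves (\ref{eq:N}).

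Now make the finite flat base change $z=\tilde y^{p^a}$ on the target of $u_m$. Since $\tilde y^{p^a}-y^{p^a}\equiv(\tilde y-y)^{p^a}$ modulo $p$, the space (\ref{eq:N}) becomes $\{d(y,\tilde y)^{p^a}>\epsilon^2\}$. This is a locally trivial bundle of open discs over the $\tilde y$-line. So the map $\cO_{\PP^1}\to Ru_{m*}\Omega^\bullet_{\cN/\PP^1}$ becomes an isomorphism after a finite faithfully flat base change, and hence it is an isomorphism.

On $\cN$ we have $\omega_m=u_m^*\cO(-1)$ and $\Omega_m=u_m^*\Omega^1_{\PP^1}$, while $\cV^{(m)}$ is constant. Up to this constant factor, the map of the lemma is therefore
\[
H^1(\PP^1,\cO(-k_m)\otimes\Omega^1)\longrightarrow\Sym^{k_m}\mathbf N_m\otimes H^1(\PP^1,\Omega^1).
\]
It is Serre dual to the isomorphism $(\Sym^{k_m}\mathbf N_m)^\vee\cong H^0(\PP^1,\cO(k_m))$.
\end{proof}

\subsection{The orthogonality relation}

\begin{prop}\label{prop:orth}
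Let $X=X_{n,m}$ and $X'=X_{m,m+a}$, where $a=m-n$. Let $\eta\in H^2_{\rm dR}(X,\cV)$ and $\theta\in H^2_{\rm dR}(X',\cV^\vee)$ both lie in $\Fil_m$. If the restriction of $\eta$ to $Z_m$ is zero, then $\eta\cup\varphi^a\theta=0$.
\end{prop}

\begin{proof}
Lift $\eta$ to $\tilde\eta\in\HH^2(X,\cF_m(\cV))$. By assumption $\eta$ vanishes on the full tube of $Z_m$, and hence on $\cN$. By Lemma~\ref{lem:N}, $\tilde\eta$ vanishes on $\cN$.

Let $g\colon\overline X\to\overline X{}'$ be the $a$-th power of the relative Frobenius, with the Frobenius isogeny. Choose a local basis $b_1,b_2$ of $\tilde g^*\cH'_m$ such that $b_1$ spans $\tilde g^*\omega'_m$. Then $d_1=p^{-1}\Fr^ab_1$ and $d_2=\Fr^ab_2$ form a basis of $\cH_m$, and $d_2$ spans $\cC_m$ modulo $p$. If $hd_1+h'd_2$ generates $\omega_m$, then $h$ lifts an equation of $Z_m$. In $\tilde g^*\cH'_m$ the line $\omega_m$ is spanned by $hb_1+ph'b_2$. On $\cU$ its distance from $\tilde g^*\omega_m'$ is $|ph'/h|<\epsilon$. By Lemma~\ref{lem:transport}, the image $\bar\theta$ of $\varphi^a\theta$ in $\HH^2(X,\DR(\cV^\vee)/\cF_m(\cV^\vee))$ vanishes on $\cU$.

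The class $\eta\cup\varphi^a\theta$ is the product of $\tilde\eta$ and $\bar\theta$ under (\ref{eq:pair}). These two classes vanish on the two members of an open covering, so their product is zero.
\end{proof}

We also need a partial Frobenius morphism of the kind used in \cite{helm,tx}.

\begin{lem}\label{lem:partial}
If $f\geq3$, there are Hecke equivariant injections $H(X_{i,i+2})\to H(X_{i,i+1})$ for $i\in\Z/f\Z$ which commute with $\varphi$ and carry $\Fil_i$ into $\Fil_i$.
\end{lem}

\begin{proof}
On $\overline X_{i,i+1}$, the $p$-th power operation on the Lie algebra of $A[w^\infty]$ maps the $\tau_{i+1}$-component to the $\tau_{i+2}$-component, which is zero. The former component is therefore the Lie algebra of an $\cO_K$-stable subgroup scheme $\mathcal K$ of height one. Replace $A[w^\infty]$ by $A[w^\infty]/\mathcal K$, and $A[\bar w^\infty]$ by the dual of this quotient. On Dieudonn\'e modules, this replaces $\mathsf M_{i+2}$ by $\Fr\mathsf M_{i+1}$ and keeps the other $\mathsf M_j$. We thus obtain a morphism $g\colon\overline X_{i,i+1}\to\overline X_{i,i+2}$ which is bijective on points. It is finite and surjective, so $g^*$ is injective. These morphisms commute with Hecke correspondences and with the relative Frobenius. The isogeny is an isomorphism on $\cH_i$ which matches the Hodge lines modulo $p$. Hence Lemma~\ref{lem:transport} applies with $m=i$ on the whole generic fibre.
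\end{proof}

\section{Cohomological automorphic representations}\label{sec:aut}

\subsection{Completed cohomology}
Let $\pi$ be an automorphic representation of $G(\mathbf A)$ with $\pi_\infty\cong V\otimes V^v$ which has vectors fixed by $J_0U_p^vU^p$. Let $\pi_v$ be its component at $J$, and put $\pi_\alg=\pi_v\otimes V$. For a module $Y$ over the prime-to-$p$ Hecke algebra of level $U^p$, let $Y[\pi]$ be the space of homomorphisms from $(\pi^p_{\rm fin})^{U^p}$ to $Y$. Define
\[
\widehat S=\Hom_{U_p^v}\bigl(V^v,\,C^0(G(\Q)\backslash G(\mathbf A_{\rm fin})/U^p,L)\bigr)=\bigoplus\nolimits_s\mathrm{Ind}_{\Gamma_s}^J(V^v)^\vee,\qquad\widehat\Pi=\widehat S[\pi],
\]
where the induction is continuous. We have $S=\Hom_{J_0}(V,\widehat S)$: a function $\phi\in S$ sends $y\in V$ to the function $g\mapsto\langle\phi(g\Lambda_0),gy\rangle$.

The representation $\pi$ occurs in the restriction of an automorphic representation $\pi_B\boxtimes\chi$ of $(B^\times\times M^\times)/F^\times$; see \cite{ls}. Let $\rho$ be the two-dimensional representation of $\mathrm{Gal}(\overline M/M)$ attached to the base change of $\pi$, and let $r$ be its restriction at $w$. By \cite{ch}, $r$ is crystalline, its Hodge--Tate weights at $\tau_j$ differ by $k_j+1$, and $\gamma$ is a ratio of the two Satake parameters of $\pi_v$.

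{\em From now on we assume that $r$ is generic and non-critical.} The eigenvalue $t$ of $T$ on $\pi_v^{J_0}$ is then nonzero, since $\gamma\neq-1$. Moreover $r$ is neither a sum of characters nor induced from a quadratic extension, since these would force criticality and $\gamma=-1$, respectively. Thus $\pi_B$ is neither a character nor dihedral. Consequently $\rho$ is irreducible \cite{br92} and not induced, and the Zariski closure of its image contains $\mathrm{SL}_2$.

We use the following known facts. For $j\in\Z/f\Z$, let $\rho^{(j)}$ be the transport of $\rho$ along the embedding of $M\subset M_w=K$ given by $\tau_j$.

\begin{prop}\label{prop:known}
\begin{enumerate}
\item The space $S[\pi]$ is a line, and $\Hom_J(\pi_\alg,\widehat\Pi)=\Hom_{J_0}(V,\widehat\Pi)=S[\pi]$.
\item Let $H_{\text{\rm\'et}}$ be the $\pi$-part of the second \'etale cohomology of the Shimura surface of type $\{0,a\}$, with coefficients in $(V\otimes V^v)^\vee$. There is a number field $R\subset K$ such that the semisimplification of $H_{\text{\rm\'et}}$ over $R$ is a twist of $\rho^{(0)}\otimes\rho^{(a)}$ by a character.
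\end{enumerate}
\end{prop}

\begin{proof}
Since $\pi_B$ is not dihedral, every constituent of the restriction of $\pi_B\boxtimes\chi$ to $G(\mathbf A)$ is automorphic with multiplicity one. Every automorphic representation which agrees with $\pi$ at almost all places is such a constituent. The same holds for $G'$ and the Jacquet--Langlands transfer of $\pi_B$. See \cite{ll,ls} and \cite[Theorem~4.1.2]{ram}. This gives (1), and shows by Matsushima's formula that $\dim H_{\text{\rm\'et}}=4$. For the Galois action in (2), see \cite{rei} and \cite[Sections~5 and 6]{nek}. One may take for $R$ the composite of the reflex field with $\tau_0(M)$ and $\tau_a(M)$.
\end{proof}

\subsection{The tensor structure}
We first equip $H_{\text{\rm\'et}}$ and $H(X)[\pi]$ with bilinear forms. For $g=(b,z)$ put $\det g=\mathrm{Nrd}(b)z^2$, which is a central element of $G$. Then $g^{-1}\det g=(\bar b,z)$. At a finite place, $\bar b$ is conjugate to a regular semisimple $b$ by an element of reduced norm $-1$, and such an element lies in $G$. Comparing characters, we obtain $\pi_{\rm fin}^\vee\cong\pi_{\rm fin}\otimes\xi$, where $\xi^{-1}$ is the composite of $\det$ with the central character of $\pi$. The analogous identity holds for $V\otimes V^v$.

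As $U^p$ is small, the algebraic automorphic character $\xi$ defines a nowhere vanishing horizontal section of a coefficient system of rank one. The line which it spans is preserved by the Galois action and by Frobenius. Multiplication by this section identifies the $\pi$-part of the cohomology of $\cV$ with the $\pi^\vee$-part of the cohomology of $\cV^\vee$, and it respects each $\Fil_m$. Poincar\'e duality now gives nondegenerate bilinear forms on $H_{\text{\rm\'et}}$ and on $H(X)[\pi]$. The first one is Galois invariant up to a character.

On $D\otimes D$ we use the symmetric form $\langle y\otimes z,y'\otimes z'\rangle=(y\wedge y')(z\wedge z')$.

\begin{prop}\label{prop:tensor}
Fix $0<a<f$. There are isomorphisms $\kappa_i\colon H(X_{i,i+a})[\pi]\to D\otimes D$ for $i\in\Z$ with the following properties.
\begin{enumerate}
\item Up to nonzero scalars, $\kappa_i$ respects the forms, $\kappa_i\circ\varphi=\kappa_{i+1}$, and $\kappa_{i+f}=(\Phi\otimes\Phi)\circ\kappa_i$.
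\item The space $H^0(X_{i,i+a},\cW)[\pi]$ maps isomorphically to $\ell_i\otimes\ell_{i+a}$.
\item The images of $\Fil_i$ and $\Fil_{i+a}$ are the planes $\ell_i\otimes D$ and $D\otimes\ell_{i+a}$ in some order. They occur in this order if $k_i\neq k_{i+a}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Goursat's lemma, the derived group of the connected monodromy group of $\rho^{(0)}\oplus\rho^{(a)}$ is either $\mathrm{SL}_2\times\mathrm{SL}_2$ or a diagonal $\mathrm{SL}_2$. In the first case $H_{\text{\rm\'et}}$ is irreducible and the invariant form is unique up to a scalar. In the second case its constituents have dimensions $3$ and $1$, and self-duality forces it to be their direct sum. The summands are orthogonal, and the form is unique up to a scalar on each. After enlarging $E$ and rescaling one summand, we obtain in both cases an isomorphism of $H_{\text{\rm\'et}}$ with a twist of $\rho^{(0)}\otimes\rho^{(a)}$ which respects the forms up to a scalar.

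Restrict this isomorphism to $\mathrm{Gal}(\overline K/K)$ and apply the crystalline comparison theorem \cite{fal}. On $\tau_i$-components, it identifies $H(X_{i,i+a})[\pi]$ with the tensor product of $D_i\otimes D_{i+a}$ and a line. Composing with $\varphi^i\otimes\varphi^{i+a}$, we obtain maps $\kappa_i$ satisfying (1).

Over $\mathbf C$, Matsushima's formula decomposes $H(X_{i,i+a})[\pi]$ into four lines of harmonic forms. They are indexed by the set $I\subset\{i,i+a\}$ of variables in which the form is holomorphic. The Hodge degree of such a line is $\sum_{j\in I}(k_j+1)$ up to a common shift. The line with $I=\{i,i+a\}$ is $H^0(\cW)[\pi]$, the last step of the Hodge filtration; this gives (2). The forms with $j\in I$ lie in the Dolbeault resolution of $\cF_j(\cV)$, so $\dim\Fil_j\geq2$. On the other hand $\Fil_j$ is isotropic by (\ref{eq:pair}). Thus $\Fil_i$ and $\Fil_{i+a}$ are two distinct isotropic planes containing $\ell_i\otimes\ell_{i+a}$, and there are exactly two such planes. If $k_i\neq k_{i+a}$, the Hodge filtration has a step of dimension two. On both sides it is the plane attached to the index with the larger weight. This proves (3).
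\end{proof}

\section{Periods of holomorphic eigenforms}\label{sec:per}

For $y\in E^\times$ put
\[
c(y)=p(1+\gamma)(1-y),\qquad c'(y)=t\,(y-\gamma).
\]
Since $\gamma\neq\pm1$ and $t\neq0$, the map $y\mapsto(c(y):c'(y))\in\PP^1$ is well defined and injective.

\begin{thm}\label{thm:period}
Write $x(r)=(x_i)_i$. There is $x^\sharp\in\{(x_i)_i,(x_{i+1})_i\}$ such that, for every $i$ and every nonzero $\omega\in H^0(X_i,\cW)[\pi]$, the two periods of $\omega$ in the line $S[\pi]$ are not both zero and satisfy
\[
\bigl(\per(\omega):\per'(\omega)\bigr)=\bigl(c(x^\sharp_i):c'(x^\sharp_i)\bigr).
\]
We have $x^\sharp=x(r)$ if $f\geq3$, or if $f=2$ and $k_0\neq k_1$.
\end{thm}

\begin{proof}
We identify each $H(X_i)[\pi]$, $i\in\Z$, with $D\otimes D$ by $\kappa_i$. Let $P_i^-$ and $P_i^+$ be the images of $\Fil_i$ and $\Fil_{i+1}$. By Proposition~\ref{prop:tensor}~(3), each index $i$ is of one of the following two kinds:
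\[
\text{{\em straight}: }(P_i^-,P_i^+)=(\ell_i\otimes D,\,D\otimes\ell_{i+1}),\qquad
\text{{\em crossed}: }(P_i^-,P_i^+)=(D\otimes\ell_{i+1},\,\ell_i\otimes D).
\]
The kind depends only on $i$ modulo $f$. The maps $\per$ and $\per'$ become linear forms $\lambda$ and $\lambda'$ on $D\otimes D$, and these are nonzero by (\ref{eq:int}). Up to scalars they do not depend on $i$, because the relative Frobenius respects the two families of curves.

\smallskip
{\em Step 1: incidence relations.} Apply Proposition~\ref{prop:orth} to $X_i$ with $(n,m)=(i,i+1)$. It shows that $P_i^+\cap\ker\lambda$ is orthogonal to $P^-_{i+1}$. This plane is its own orthogonal complement. The same argument applies with $(n,m)=(i+1,i+f)$, in which case $X'=X_{i+f-1}$. We obtain
\begin{equation}\label{eq:inc}
0\neq P_i^+\cap\ker\lambda\subset P^-_{i+1},\qquad 0\neq P_i^-\cap\ker\lambda'\subset P^+_{i+f-1}.
\end{equation}

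Suppose that both kinds occur. By periodicity, there is an $i$ which is straight while $i+1$ is crossed. The first relation for $i$ shows that $D\otimes\ell_{i+1}$ meets $D\otimes\ell_{i+2}$, so $\ell_{i+1}=\ell_{i+2}$. The second relation for $i+1$ gives $\ell_{i+2}=\ell_{i+1+f}$ in the same way. Then $\ell_{i+1}$ is stable under $\Phi$, a contradiction. Hence all indices are of the same kind.

The intersections of planes in (\ref{eq:inc}) are now lines. We conclude that, for all $i\in\Z$, the form $\lambda$ kills $\ell_i\otimes\ell_{i+d}$ and the form $\lambda'$ kills $\ell_i\otimes\ell_{i+d'}$, where
\[
(d,d')=(0,f)\ \text{ in the straight case},\qquad (d,d')=(2,2-f)\ \text{ in the crossed case}.
\]

\smallskip
{\em Step 2: the two linear forms.} Put $e_{jk}=e_j\otimes e_k$. The line $\ell_i\otimes\ell_{i+d}$ is spanned by
\[
e_{11}+(a_{i+d}e_{12}+a_ie_{21})+a_ia_{i+d}e_{22}.
\]
Replacing $i$ by $i+f$ multiplies the three summands by the distinct numbers $1,\gamma,\gamma^2$. So $\lambda$ kills each summand. Thus $\mu=a_{i+d}/a_i$ is independent of $i$, and $\lambda$ is proportional to $e_{12}^*-\mu e_{21}^*$. Likewise $\lambda'$ is proportional to $e_{12}^*-\mu'e_{21}^*$ with $\mu'=a_{i+d'}/a_i$. Explicitly,
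\[
(\mu,\mu')=(1,\gamma)\ \text{ in the straight case},\qquad(\mu,\mu')=(x_ix_{i+1},\,x_ix_{i+1}/\gamma)\ \text{ in the crossed case}.
\]

\smallskip
{\em Step 3: normalization.} By the projection formula, the line $\mathrm{Gys}(S[\pi])$ is orthogonal to $\ker\lambda$. It is therefore spanned by $\mu e_{12}-e_{21}$. On this vector the two forms of Step 2 take the values $2\mu$ and $\mu+\mu'$, whereas $(\per:\per')=(-2p:t)$ by (\ref{eq:int}). On the generator of $\ell_i\otimes\ell_{i+1}$ they take the values $a_i(x_i-\mu)$ and $a_i(x_i-\mu')$. These are not both zero, since $\mu\neq\mu'$. By Proposition~\ref{prop:tensor}~(2) we obtain
\[
\bigl(\per(\omega):\per'(\omega)\bigr)=\Bigl(-p\,\frac{x_i-\mu}{\mu}:\ t\,\frac{x_i-\mu'}{\mu+\mu'}\Bigr).
\]
This equals $(c(x_i):c'(x_i))$ in the straight case and $(c(x_{i+1}):c'(x_{i+1}))$ in the crossed case.

\smallskip
{\em Step 4: the crossed case.} By Proposition~\ref{prop:tensor}~(3), this case can occur only if all the $k_j$ are equal. It remains to show that, if it occurs for $f\geq3$, then $x_i$ is independent of $i$.

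Use Proposition~\ref{prop:tensor} with $a=2$. Up to scalars, the maps of Lemma~\ref{lem:partial} become a single automorphism $\mathbf g$ of $D\otimes D$, which commutes with $\Phi\otimes\Phi$ up to a scalar. The only double eigenvalue of $\Phi\otimes\Phi$ is $\alpha\beta$, so this scalar is $1$. Hence $\mathbf g$ preserves $Le_{11}$ and $Le_{12}+Le_{21}$, and we may assume that $\mathbf ge_{11}=e_{11}$.

For each $i$, the map $\mathbf g^{-1}$ carries $P_i^-=D\otimes\ell_{i+1}$ to $\ell_i\otimes D$ or to $D\otimes\ell_{i+2}$. Intersecting with $Le_{11}+Le_{12}+Le_{21}$, we see that it sends $e_{11}+a_{i+1}e_{12}$ to $e_{11}+a_ie_{21}$ or to $e_{11}+a_{i+2}e_{12}$. Thus the fixed vector $\mathbf g^{-1}e_{12}$ equals $x_i^{-1}e_{21}$ for all $i$, or equals $x_{i+1}e_{12}$ for all $i$. In either case $x_i$ is independent of $i$.
\end{proof}

\begin{rem}\label{rem:amb}
When $f=2$ and $k_0=k_1$, the two candidates for $x^\sharp$ are the Hodge parameters of $r$ and of its conjugate. To choose between them, one has to match the two partial Hodge filtrations with the two tensor factors. For Hilbert modular varieties, Jiang and Pan \cite{jp} match partial Sen operators with tensor factors by interpolating from sufficiently general weights. We expect that an analogue for our surfaces would remove the ambiguity, but we have not proved this.
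\end{rem}

\section{Hodge parameters in completed cohomology}\label{sec:main}

\subsection{The local representation}
Let $\cW^\circ$ be the $J$-equivariant vector bundle on $\cM_i$ defined like $\cW$, with the factor $\cV^v$ omitted. Put
\[
\mathcal D_i=H^0(\cM_i,\cW^\circ)\otimes_W\cO_L=\varprojlim\nolimits_Y H^0(Y,\cW^\circ|_Y)\otimes_W\cO_L,
\]
where $Y$ runs through the closed subschemes of $\cM_i$ of finite type. Each $Y$ is proper over a truncation of $W$, so the terms of the limit have finite length. Thus $\mathcal D_i$ is a torsion free pseudocompact $\cO_L$-module, and hence a product of copies of $\cO_L$. It follows that
\[
\cB_i=\Hom^{\rm cont}_{\cO_L}(\mathcal D_i,\cO_L)[1/p]
\]
is a Banach space with dual $\mathcal D_i[1/p]$. By rigidity of quasi-isogenies, each pair $(Y,\cW^\circ|_Y)$ is fixed by an open subgroup of $J$. So $\cB_i$ is a unitary Banach representation of $J$.

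Let $C$ be the component of $Z_{i+1}$ indexed by $\Lambda_0$. A section of $\cW^\circ$ is a closed form. It therefore has a class in the second crystalline cohomology of $C$, which is $V^\vee$ after inverting $p$. This class depends continuously on the section, since the ideal of $C$ becomes nilpotent in its divided power envelope modulo any power of $p$. By duality we obtain a $J_0$-equivariant map $z_i\colon V\to\cB_i$. The component of $Z_i$ indexed by $\Lambda_0$ gives $z'_i\colon V\to\cB_i$ in the same way.

Let $\widehat\pi_\alg$ be the universal unitary completion of $\pi_\alg$. Let $\iota\colon V\to\widehat\pi_\alg$ be the map given by a spherical vector of $\pi_v$.

\begin{dfn}\label{dfn:Pi}
For $x\in\mathcal X$, let $\Pi(x)$ be the quotient of $\widehat\pi_\alg\oplus\bigoplus_{i\in\Z/f\Z}\cB_i$ by the smallest closed $J$-stable subspace containing
\[
z_i(y)-c(x_i)\,\iota(y)\qquad\text{and}\qquad z'_i(y)-c'(x_i)\,\iota(y)
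\]
for all $i$ and all $y\in V$.
\end{dfn}

This representation depends only on $\pi_\alg$ and $x$.

\begin{prop}\label{prop:classical}
There is an isomorphism $H^0(X_i,\cW)[\pi]\cong\Hom_J(\cB_i,\widehat\Pi)$, written $\omega\mapsto\psi_\omega$, such that $\psi_\omega\circ z_i=\per(\omega)$ and $\psi_\omega\circ z'_i=\per'(\omega)$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:GO}~(3), Proposition~\ref{prop:RZ} and Frobenius reciprocity give Hecke equivariant isomorphisms
\[
H^0(X_i,\cW)\cong\bigoplus\nolimits_s\bigl(\mathcal D_i[1/p]\otimes(V^v)^\vee\bigr)^{\Gamma_s}
\cong\bigoplus\nolimits_s\Hom_{\Gamma_s}\bigl(\cB_i,(V^v)^\vee\bigr)\cong\Hom_J(\cB_i,\widehat S).
\]
Explicitly, $\psi_\omega(b)(g)=\langle\omega,gb\rangle$. For $b=z_i(y)$, this is the class of $\omega$ on the component of $Z_{i+1}$ indexed by $g\Lambda_0$, evaluated at $gy$. Hence $\psi_\omega\circ z_i=\per(\omega)$, and similarly for $z'_i$. It remains to take $\pi$-parts.
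\end{proof}

\subsection{Local--global compatibility}

\begin{thm}\label{thm:main}
Let $\pi$ be as in Section~$\ref{sec:aut}$, so that $r$ is generic and non-critical. Let $x^\sharp$ be as in Theorem~$\ref{thm:period}$. Then, for $x\in\mathcal X$, the space $\Hom_J(\Pi(x),\widehat\Pi)$ is a line if $x=x^\sharp$ and is zero otherwise. Its nonzero elements are injective on $\pi_\alg$.

We have $x^\sharp=x(r)$ if $f\geq3$, or if $f=2$ and $k_0\neq k_1$. In the remaining case, $x^\sharp$ is the Hodge parameter either of $r$ or of its conjugate under $\mathrm{Gal}(K/\Q_p)$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:known}~(1) and \ref{prop:classical}, a homomorphism $\Pi(x)\to\widehat\Pi$ amounts to an element $\phi$ of the line $S[\pi]$ together with elements $\omega_i$ of the lines $H^0(X_i,\cW)[\pi]$, subject to
\[
\per(\omega_i)=c(x_i)\,\phi,\qquad\per'(\omega_i)=c'(x_i)\,\phi\qquad\text{for all }i.
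\]
By Theorem~\ref{thm:period}, the map $(\per,\per')$ is injective on $H^0(X_i,\cW)[\pi]$. Its image consists of the pairs proportional to $(c(x_i^\sharp),c'(x_i^\sharp))$. A solution is therefore determined by $\phi$. A solution with $\phi\neq0$ exists exactly when $(c(x_i):c'(x_i))=(c(x_i^\sharp):c'(x_i^\sharp))$ for all $i$, that is, when $x=x^\sharp$. Such a homomorphism is nonzero on the irreducible representation $\pi_\alg$, and hence injective on it. The last assertions follow from Theorem~\ref{thm:period}, since conjugating $r$ shifts the indices of $x(r)$ by one.
\end{proof}

\end{document}
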